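\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{invariant}[theorem]{Invariant}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\tilde{O}}

\title{Dynamic Exact Distances and Min-Plus Schur Complement\\ on Planar Digraphs in $\Ot(n^{5/8})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact distance queries in an $n$-vertex planar digraph whose arc weights are increased and decreased online. Since the work of Fakcharoenphol and Rao (FOCS 2001), the best published bound has been $\Ot(n^{2/3})$ time per operation. We give a randomized algorithm with $\Ot(n^{5/8})$ amortized update time and $\Ot(n^{5/8})$ worst-case query time.

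The algorithm maintains Schur complements along a separator tree, as Goranci, Henzinger and Peng did for effective resistances, but over the $(\min,+)$ semiring. There the Schur complement is the matrix of distances between the terminals, and it cannot be sparsified. Our main technical result is that for a plane graph with $r$ vertices and $O(\sqrt r)$ terminals on a constant number of faces, this matrix can be maintained with polylogarithmic access to its entries in $\Ot(r^{5/6})$ amortized time per update. This is polynomially less than the number of its entries.
\end{abstract}

\section{Introduction}\label{sec:intro}

Maintaining shortest paths in a planar network with changing weights is one of the central problems on dynamic planar graphs. Fakcharoenphol and Rao~\cite{FR06} showed that updates and exact distance queries can both be supported in $\Ot(n^{2/3})$ time, where $\Ot$ hides factors polylogarithmic in $n$. Later work reduced the logarithmic factors~\cite{Kle05,KMNS17,GK18}, but not the exponent. The exponent comes from a simple trade-off. The graph is cut into pieces of $r$ vertices, and each piece is replaced by the distance matrix of its $O(\sqrt r)$ boundary vertices. A query takes $\Ot(n/\sqrt r)$ time, and an update recomputes one matrix in $\Ot(r)$ time.

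Das, Probst Gutenberg and Wulff-Nilsen~\cite{DPW22} obtained $\Ot(\sqrt n)$ time per operation when weights only decrease, and also when the whole update sequence is known in advance. They left the online problem open and identified weight increases as the obstacle. The recent overview of Karczmarz and W{\l}odarczyk~\cite{KW26} still lists $2/3$ as the best online exponent.

For effective resistances, the same exponent was brought down to $1/2$ by Goranci, Henzinger and Peng~\cite{GHP18}. They store an approximate Schur complement at every node of a separator tree, obtain the one at a node from those at its children, and repair one root-to-leaf path per update. In this paper we carry that scheme over to exact distances and use it to break the $n^{2/3}$ barrier.

\paragraph{Min-plus Schur complement.} Eliminating a vertex $z$ in the $(\min,+)$ semiring replaces each length $w(u,v)$ by $\min\{w(u,v),\,w(u,z)+w(z,v)\}$. Eliminating all non-terminals leaves the matrix of distances between the terminals. We call it the \emph{min-plus Schur complement}. It is also known as the dense distance graph~\cite{FR06}.

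\paragraph{The problem.} We are given a planar digraph $G$ with $n$ vertices. A weight is either $\infty$ or a non-negative integer that fits in a machine word. The following operations arrive one at a time.
\begin{itemize}[noitemsep]
\item \textsc{SetWeight}$(e,x)$: Change the weight of the arc $e$ to $x$.
\item \textsc{Distance}$(s,t)$: Return the exact distance from $s$ to $t$.
\end{itemize}
The weight $\infty$ allows arcs to be deleted and inserted again. This is the model of~\cite{FR06,DPW22}.

\subsection{Our Results}

Our algorithms are Monte Carlo. For any polynomially long sequence of operations, which may depend on earlier answers, all guarantees hold with probability at least $1-n^{-c}$, for any desired constant $c$.

\begin{theorem}\label{thm:main}
There is a data structure for exact distances in an $n$-vertex planar digraph that is initialized in $\Ot(n)$ time, processes any $U$ updates in total time $\Ot(n^{9/8}+U\cdot n^{5/8})$, and answers each query in $\Ot(n^{5/8})$ time.

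More generally, for every $1\le r\le n$, one can achieve total update time $\Ot(nr^{1/6}+U\cdot r^{5/6})$ and query time $\Ot(n/\sqrt r)$.
\end{theorem}

The one-time term $n^{9/8}$ can be counted as preprocessing, so the amortized update time is $\Ot(n^{5/8})$. The theorem rests on the following result, which may be useful elsewhere.

\begin{theorem}\label{thm:schur}
Consider a connected plane digraph with $O(r)$ vertices and $O(\sqrt r)$ terminals that lie on $O(1)$ faces. Its min-plus Schur complement can be maintained under $U$ weight changes in total time $\Ot(r^{7/6}+U\cdot r^{5/6})$, so that any entry can be read in $\Ot(1)$ time.
\end{theorem}

Two limitations remain. We do not reach the bound $\Ot(\sqrt n)$ that is known offline. Also, the underlying planar graph is fixed, so we do not support insertions that force a new embedding.

\paragraph*{Comparison to~\cite{GHP18} and~\cite{DPW22}.}
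From~\cite{GHP18} we take the architecture: Schur complements on a separator tree, composed bottom-up, with a vertex made into a terminal by working along one path of the tree. In that paper a node is cheap to recompute because its Schur complement has a sparse approximation. An exact distance matrix has no such substitute, so we have to repair it without looking at most of its entries. From~\cite{DPW22} we take the treatment of weight decreases and the reduction of the fully dynamic problem to the decremental one. We reprove both in the form we need in Section~\ref{sec:decrease}. The new part is the decremental algorithm of Section~\ref{sec:decremental}.

\subsection{Our Techniques}

Consider a node of the separator tree whose children have $K$ terminals in total. We maintain the distances from the node's own terminals, the \emph{sources}, to all terminals of its children. Recomputing them takes $\Ot(K^2)$ time, and we aim at $\Ot(K^{5/3})$. Let $L\approx K^{1/3}$.

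We cut the sources on a face into blocks of $L$ consecutive ones, and recompute shortest paths from scratch only for the two ends of each block. Two targets belong to the same \emph{class} of a block if the paths to them from the two ends merge at the same vertex. By planarity, the distances to the members of a class differ by offsets that are common to the whole block, so it suffices to store $L$ members of each class. When a weight increases, the targets that are affected for every source of the block lie in a single class. Moreover, each target is affected for only part of a block in $O(1)$ blocks. Hence an update destroys $O(K)$ stored pairs of a block and a target, and this bounds the amortized number of new pairs. This way of counting is modelled on Demetrescu and Italiano~\cite{DI04}. The use of subtrees shared by an interval of sources comes from multiple-source shortest path algorithms~\cite{Kle05,DKPW22}.

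To compute a new distance we must find the best last hop, which passes through one of the children. For this, each source keeps a lower envelope of its stored targets. The main difficulty is that these envelopes depend on the matrices of the children, and one such matrix changes in every update. We therefore let the envelopes refer to an old \emph{snapshot} of the matrices. We then apply the class argument a second time, to the reversed child. It shows that the entries changed since the snapshot split into few rectangles on which the matrix is a row term plus a column term. For each rectangle we compute a second kind of envelope, taken over the sources, in time nearly linear in its number of rows. A potential argument shows that a new snapshot is needed only once in about $L$ updates.

\paragraph*{Other Related Work.}
Abboud and Dahlgaard~\cite{AD16} proved a lower bound of $n^{1/2-o(1)}$ per operation under the APSP conjecture. A refutation of that conjecture has recently been announced; see the discussion in~\cite{KW26}. For undirected planar graphs, $(1+\varepsilon)$-approximate distances can be maintained in $n^{o(1)}$ time~\cite{FGPP24}. Reachability can be maintained in $\Ot(\sqrt n)$ time when the embedding is fixed~\cite{DS07}, and in $O(n^{0.664})$ time under arbitrary planarity-preserving updates~\cite{KW26}. Dynamic single-source distances are studied in~\cite{CK22}. Static exact distance oracles with polylogarithmic query time can be built in almost-linear time~\cite{MP26}.

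\section{Preliminaries}\label{sec:prelim}

\subsection{Networks and Separator Trees}

We first bring $G$ into a normal form of size $O(n)$, without changing any distance. We add edges of weight $\infty$ to make it connected, and we give every edge both of its arcs, the missing ones with weight $\infty$. We replace vertices of high degree by paths of weight zero, so that every vertex has at most three neighbors. We represent $\infty$ by a number larger than any possible finite distance. Finally, we draw the two arcs of each edge side by side and subdivide each arc by a \emph{midpoint}. The first half of an arc carries its weight, and the second half has weight zero. Thus an update changes one half-arc leaving an original vertex $y$. We call it an \emph{update at $y$}.

\begin{definition}[Network]
Let $X$ be a set of original vertices that induces a connected subgraph. The \emph{network} $P$ of $X$ consists of all half-arcs incident to $X$. Its \emph{entries} are the midpoints of the arcs entering $X$, and its \emph{exits} are the midpoints of the arcs leaving $X$. Entries and exits are called \emph{ports}, and a face of $P$ containing a port is a \emph{hole}. We write $D_P$ for the matrix of distances in $P$ from entries to exits, and $|P|$ for $|X|$.
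\end{definition}

Ports have degree one in $P$. Every entry reaches every vertex of $X$, and every vertex of $X$ reaches every exit. The next lemma is a consequence of $r$-divisions with few holes~\cite{KMS13}. The proofs omitted from this section are in Appendix~\ref{app:prelim}.

\begin{lemma}\label{lem:division}
Let $X$ be a connected set of $N$ vertices and let $\rho\ge1$. In $\Ot(N)$ time we can partition $X$ into connected parts of at most $\rho^2$ vertices, such that $O(N/\rho)$ edges join different parts. Each part is incident to $O(\rho)$ of these edges, and they lie in $O(1)$ of its faces.
\end{lemma}

We apply the lemma to $G$ with $\rho=\sqrt r$, and call the networks of the parts \emph{pieces}. Each piece has $O(\sqrt r)$ ports and $O(1)$ holes, and all pieces together have $O(n/\sqrt r)$ ports. Each piece is the root of a \emph{separator tree}. A node with $N\ge2$ vertices has as children the networks of the parts obtained with $\rho^2=N/2$, and the leaves are single vertices. Let $K_P$ be the total number of ports of the children of $P$.

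\begin{lemma}\label{lem:tree}
The separator tree of a piece $Z$ with $k_Z$ ports has height $O(\log n)$. Each node $P$ has $O(\log n)$ holes and satisfies $K_P=O(\sqrt r)$. Moreover, $\sum_P K_P^2=\Ot(|Z|+k_Z^2)$.
\end{lemma}

\subsection{Unique Shortest Paths and Path Handles}

We give each half-arc the \emph{length} $M\cdot(\text{its weight})+\xi$. Here $\xi$ is drawn once, independently and uniformly, from $\{1,\dots,n^{c'}\}$ for a large constant $c'$, and $M$ exceeds the sum of all $\xi$. From now on, distances $d(\cdot,\cdot)$ refer to lengths. The true distance is recovered by dividing by $M$ and rounding down. The following is a form of the isolation lemma~\cite{MVV87}.

\begin{lemma}\label{lem:generic}
With high probability, the following hold in every node and for every weight assignment used by the algorithm.
\begin{enumerate}[noitemsep]
\item Shortest paths are unique.
\item If $d(x,u)+d(x',u')=d(x,u')+d(x',u)<\infty$, then the two shortest paths on the left use the same multiset of half-arcs as the two on the right.
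\end{enumerate}
\end{lemma}

We assume these properties throughout. We represent a path by a \emph{handle}, which is a persistent balanced tree over its half-arcs. Each tree node stores the size, the length and a Karp--Rabin fingerprint~\cite{KR87} of its subsequence, together with $\Ot(1)$ additive counters that are used only in Lemma~\ref{lem:cover}. In $\Ot(1)$ time we can concatenate handles, extract a prefix or suffix, and find the longest common prefix or suffix of two paths by binary search. A handle stays valid as long as no half-arc of its path changes its length.

A \emph{path oracle} for $P$ takes an entry and an exit, and returns a handle of the shortest path between them in $\Ot(1)$ time.

\subsection{Monge Matrices}

A matrix $A$ is \emph{Monge} if $A[i,j]+A[i',j']\le A[i,j']+A[i',j]$ whenever $i<i'$ and $j<j'$. Submatrices of Monge matrices are Monge. A \emph{Monge cover} of $P$ is a family of submatrices of $D_P$ with the following properties. Together they contain every element of $D_P$. Each is Monge under a specified order of its columns, its rows are consecutive entries of one hole, and its columns lie on one hole. Each port occurs in $\Ot(1)$ of them.

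\begin{lemma}\label{lem:cover}
Given a path oracle for a node with $k$ ports, a Monge cover can be computed in $\Ot(k)$ time.
\end{lemma}

The next lemma is the algorithm of Fakcharoenphol and Rao~\cite{FR06}, with the range-minimum structure of Kaplan, Mozes, Nussbaum and Sharir~\cite{KMNS17}.

\begin{lemma}[\cite{FR06,KMNS17}]\label{lem:fr}
Let a digraph with non-negative lengths be given by a list of arcs and a list of Monge matrices. Each matrix represents all arcs from its rows to its columns, and its elements can be read in $\Ot(1)$ time. Then a shortest path tree from a given vertex can be computed in $\Ot(S)$ time, where $S$ is the total number of vertices, listed arcs, rows and columns.
\end{lemma}

We also use a dynamic lower envelope in the style of Overmars and van Leeuwen~\cite{OvL81}.

\begin{lemma}[Exit envelope]\label{lem:exitenv}
Fix a matrix $D_B$, with $\Ot(1)$-time access, and a Monge cover of it. We can maintain an initially empty set of entries $p$ with values $\alpha(p)$ under insertions and deletions, and answer the following query: given an exit $v$ and an interval $Q$ of the entries of one hole, find the stored $p\in Q$ that minimizes $\alpha(p)+D_B[p,v]$. Each operation takes $\Ot(1)$ time.
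\end{lemma}

\section{Useful Properties of Min-Plus Schur Complement}\label{sec:properties}

We first record how Schur complements compose. We then study the shortest paths that start on one hole, and how an update affects them.

\subsection{Composability and Terminal Additions}

Let $P$ be a non-leaf node and let $V$ be the set of exits of its children. It contains the exits of $P$. The ports of the children cut any path of $P$ into \emph{hops}, each lying in one child. A hop of a shortest path is a shortest path of that child.

\begin{lemma}\label{lem:compose}
Suppose that all proper descendants of $P$ have path oracles and Monge covers.
\begin{enumerate}[noitemsep]
\item Handles of the shortest paths from one entry of $P$ to all of $V$ can be computed in $\Ot(K_P)$ time.
\item Let $y$ be an original vertex of $P$. For all non-leaf nodes $P'$ between $P$ and the leaf of $y$, we can compute handles of the shortest paths in $P'$ from $y$ to all exits of the children of $P'$, and from all entries of these children to $y$. The total time is $\Ot(\sqrt r)$.
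\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply Lemma~\ref{lem:fr} to the Monge covers of the children, and concatenate the handles of the hops along the resulting tree. For (2), start at the leaf of $y$, which has constant size, and move upwards. At $P'$, the previous step provides the shortest paths from $y$ to the exits of the child containing $y$. Add them as listed arcs and proceed as in (1). Paths into $y$ are symmetric. There are $O(\log n)$ nodes $P'$, each with $K_{P'}=O(\sqrt r)$.
\end{proof}

Following~\cite{GHP18}, we call the procedure in (2) \textsc{AddTerminal}$(y)$.

\subsection{Blocks of Sources}\label{sec:blocks}

Fix a hole of a node $P$, and let $s_1,\dots,s_k$ be its entries in cyclic order. We call them \emph{sources}. Let $v$ be an exit of $P$ or of one of its children. We write $\pi_m(v)$ for the shortest path from $s_m$ to $v$ in $P$, and $d_m(v)$ for its length.

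The shortest paths into $v$ form a plane tree $T_v$, whose root $v$ has a single child. Let $\prec_v$ be the preorder of $T_v$, where the children of a vertex are visited clockwise, starting from the arc to its parent. Given handles of the paths from $x$ and $x'$ to $v$, we can find the lowest common ancestor of $x$ and $x'$ and compare them under $\prec_v$ in $\Ot(1)$ time. To do so, remove the longest common suffix of the two paths, and inspect the embedding at the vertex where it begins.

The sources are leaves of $T_v$, and they can be joined to a point inside the hole by curves that cross neither each other nor $T_v$. Hence a walk around $T_v$ meets them in their cyclic order. We choose the direction of the numbering accordingly, which does not depend on $v$. Then
\begin{equation}\label{eq:shift}
s_{j+1}\prec_v\dots\prec_v s_k\prec_v s_1\prec_v\dots\prec_v s_j\qquad\text{for some } j=j(v)\in\{1,\dots,k\}.
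\end{equation}
An interval $[a,b]$ is \emph{regular} for $v$ if $s_a\preceq_v s_b$. Its \emph{merge vertex} for $v$ is the lowest common ancestor of $s_a$ and $s_b$ in $T_v$.

\begin{lemma}\label{lem:sandwich}
Let $\mu$ be the merge vertex of $[a,b]$ for $v$.
\begin{enumerate}[noitemsep]
\item If $[a,b]$ is regular, then $s_a\prec_v s_{a+1}\prec_v\dots\prec_v s_b$, and $\pi_m(v)$ contains $\mu$ for all $a\le m\le b$.
\item If $[a,b]$ is irregular, then $\pi_m(v)$ contains $\mu$ for all $m\le a$ and all $m\ge b$.
\item Among intervals that overlap at most in their endpoints, at most one is irregular for $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:shift}, the interval is irregular exactly if $a\le j(v)<b$. This gives (3) and the order in (1). In both (1) and (2), the sources in question lie between $s_a$ and $s_b$ in the preorder. The descendants of $\mu$ form an interval of the preorder that contains $s_a$ and $s_b$.
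\end{proof}

Now partition $\{1,\dots,k\}$ into disjoint intervals, called \emph{blocks}. The \emph{label} of $v$ for a block $I=[a,b]$ is its merge vertex if $I$ is regular for $v$. Otherwise it is a symbol used for no other port. Lemma~\ref{lem:sandwich}(1) gives the following.

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $v\neq v'$ have the same label $\mu$ for $I=[a,b]$, and let $m\in I$. Then $\pi_m(v)$ is the part of $\pi_m(v')$ up to $\mu$, followed by the part of $\pi_a(v)$ after $\mu$. In particular, $d_m(v)-d_m(v')=d_a(v)-d_a(v')$.
\end{lemma}

Next, let $y$ be an original vertex of $P$. The descendants of $y$ in $T_v$, including $y$, form an interval $Y$ of $\prec_v$. Suppose that the block $I=[a,b]$ is regular for $v$. We say that $v$ is \emph{covered} for $I$ if the $\prec_v$-interval from $s_a$ to $s_b$ is contained in $Y$, and \emph{clear} for $I$ if that interval is disjoint from $Y$. In all other cases, including the irregular one, $v$ is \emph{mixed} for $I$. The type of $v$ is determined in $\Ot(1)$ time by handles of the paths from $s_a$, $s_b$ and $y$ to $v$.

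\begin{lemma}[Effect of an update]\label{lem:marks}
For every $y$, the following hold.
\begin{enumerate}[noitemsep]
\item Each $v$ is mixed for at most three blocks. The union of the blocks for which $v$ is clear consists of $O(1)$ intervals.
\item All ports that are covered for a block $I$ have the same label for $I$.
\item If $v$ is clear for $I$, then increasing the length of a half-arc incident to $y$ changes neither the label of $v$ for $I$, nor $\pi_m(v)$ or $d_m(v)$ for any $m\in I$.
\item The sources $s_m$ for which $\pi_m(v)$ contains $y$ form a cyclic interval.
\end{enumerate}
\end{lemma}
\begin{proof}
At most one block is irregular for $v$, and the regular blocks span disjoint intervals of $\prec_v$. If such an interval meets $Y$ without being contained in it, then it contains an end of $Y$. The blocks for which $v$ is clear are the regular blocks before $Y$ and those after $Y$. With \eqref{eq:shift}, this proves (1).

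If $v$ is covered, then $\pi_a(v)$ and $\pi_b(v)$ both contain $y$. So the label of $v$ is the first common vertex of the shortest paths from $s_a$ and $s_b$ to $y$, which does not depend on $v$. This proves (2).

If $v$ is clear, then no path $\pi_m(v)$ with $m\in I$ contains $y$. These paths keep their lengths and remain shortest, and the label is determined by two of them. This proves (3). Finally, (4) follows from \eqref{eq:shift}, because $Y$ is an interval.
\end{proof}

Everything in this subsection also applies after reversing all arcs. Blocks then consist of consecutive \emph{exits} of one hole, and the \emph{entries} receive labels and types.

\subsection{Lower Envelopes over the Sources}

Lemma~\ref{lem:exitenv} fixes the values of the entries and lets the exit vary. We also need envelopes in which the source varies. The matrix $(d_m(u))_{m,u}$ is not Monge in general, because the ports of the children do not lie on one face of $P$. We use a weaker property instead.

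\begin{lemma}\label{lem:pair}
Suppose that a handle of $\pi_m(v)$ is available in $\Ot(1)$ time for all $m$ and all $v\in V$. Let $u,u'\in V$ and $g(m)=d_m(u)-d_m(u')$. For every $c$, the set $\{m: g(m)<c\}$ is a cyclic interval, and it can be found in $\Ot(1)$ time.
\end{lemma}
\begin{proof}
Suppose that $m_1,m_2,m_3,m_4$ are in cyclic order, with $g(m_1),g(m_3)<c\le g(m_2),g(m_4)$. The union of $\pi_{m_1}(u)$ and $\pi_{m_3}(u)$ connects $s_{m_1}$ to $s_{m_3}$. The union of $\pi_{m_2}(u')$ and $\pi_{m_4}(u')$ connects $s_{m_2}$ to $s_{m_4}$. As the four sources lie on one face, some $\pi_i(u)$ with $i\in\{m_1,m_3\}$ meets some $\pi_j(u')$ with $j\in\{m_2,m_4\}$. Exchanging their suffixes gives $d_i(u')+d_j(u)\le d_i(u)+d_j(u')$, that is, $g(j)\le g(i)$. This is a contradiction, so the set is a cyclic interval.

It follows that $g$ is monotone on each of the two arcs of the cycle between a minimizer and a maximizer. Once these are known, two binary searches find the interval. We show how to find a maximizer; for a minimizer, exchange $u$ and $u'$.

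Keep a set of candidates that contains a maximizer, initially all sources. In each round, pick three candidates that split the others into three nearly equal cyclic groups.
\begin{itemize}
\item Suppose that their values are distinct, say $g(i)>g(j)>g(l)$. The set $\{m:g(m)>g(j)\}$ is a cyclic interval that contains $i$ but neither $j$ nor $l$. So we may discard the open arc between $j$ and $l$ that avoids $i$.
\item Suppose that $g(i)=g(j)$ for two of them, $i<j$. Let $\mu$ and $\mu'$ be the merge vertices of $[i,j]$ for $u$ and $u'$. By Lemma~\ref{lem:generic}(2), the incidence vectors of the paths satisfy $\pi_i(u)-\pi_j(u)=\pi_i(u')-\pi_j(u')$. The positive part of the left side is the path from $s_i$ to $\mu$, and that of the right side is the path from $s_i$ to $\mu'$. Hence $\mu=\mu'$. By Lemma~\ref{lem:sandwich}, on one of the two arcs between $i$ and $j$ every $\pi_m(u')$ contains $\mu$, and one comparison under $\prec_{u'}$ identifies such an arc. On this arc,
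\[
g(m)\le \bigl(d(s_m,\mu)+d(\mu,u)\bigr)-\bigl(d(s_m,\mu)+d(\mu,u')\bigr)=g(i),
\]
so we may discard its interior.
\end{itemize}
Each round discards at least one of the three groups. After $O(\log n)$ rounds only $O(1)$ candidates remain. The candidate set is always a union of $O(\log n)$ intervals, so a round takes $\Ot(1)$ time.
\end{proof}

\begin{lemma}[Source envelope]\label{lem:srcenv}
Assume the hypothesis of Lemma~\ref{lem:pair}. Let $Q\subseteq V$, where each $u\in Q$ has a value $\alpha(u)$ and a domain consisting of $O(1)$ intervals of sources. In $\Ot(|Q|)$ time we can build a structure that, given $m$, returns in $\Ot(1)$ time a port minimizing $d_m(u)+\alpha(u)$ among the $u\in Q$ whose domain contains $m$.
\end{lemma}
\begin{proof}
We have $O(|Q|)$ functions of $m$, each defined on one interval. Break ties by a fixed order. By Lemma~\ref{lem:pair}, two functions exchange their order at most twice, at positions that can be found in $\Ot(1)$ time. The lower envelope of any $q$ of them is therefore a Davenport--Schinzel sequence of order four, which has length $O(q\log q)$~\cite{SA95}. We compute the envelope by splitting the functions into two halves, recursing, and merging the two results from left to right. A query is a binary search.
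\end{proof}

\section{Dynamic Algorithms for Distances in Planar Digraphs}

We first handle weight increases. We then add weight decreases, which proves Theorem~\ref{thm:schur}, and finally answer distance queries, which proves Theorem~\ref{thm:main}.

\subsection{Decremental Min-Plus Schur Complement}\label{sec:decremental}

\begin{theorem}\label{thm:decremental}
Path oracles and Monge covers for all nodes of a piece $Z$ can be initialized in time $\Ot(|Z|+k_Z^2)$. They can be maintained under $t$ weight increases in total time $\Ot\bigl(r^{1/6}(|Z|+k_Z^2)+t\,r^{5/6}\bigr)$.
\end{theorem}

Leaves have constant size and are recomputed directly. Fix a non-leaf node $P$, and let $K=K_P$ and $L=\lceil K^{1/3}\rceil$. We treat each hole of $P$ separately, at the cost of a factor $O(\log n)$. So fix a hole with sources $s_1,\dots,s_k$.

For $v\in V$, let $B_v$ be the child that has $v$ as an exit, and write $w(p,v)=D_{B_v}[p,v]$. Let $p_m(v)$ be the entry of $B_v$ at which the last hop of $\pi_m(v)$ starts. It is either $s_m$ or a port in $V$. By uniqueness of shortest paths, it is the only such entry $p$ with $d_m(p)+w(p,v)=d_m(v)$.

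\paragraph*{Data Structure.}
We cut the sources into $O(K/L)$ blocks of at most $L$ sources. In a block $I=[a,b]$, the sources with $a<m<b$ are \emph{inner}. A \emph{class} of $I$ is a maximal subset of $V$ with a common label for $I$. A class is \emph{heavy} if it has more than $L$ members, so each block has at most $K/L$ heavy classes.

We store a \emph{snapshot} of the children, namely explicit copies of their matrices and Monge covers as of some earlier time. We also cut the exits on each hole of each child $B$ into \emph{exit blocks} of at most $L$ consecutive exits, using as few as possible. For an exit block $J$, every entry of $B$ has a label, as defined in Section~\ref{sec:blocks} for the reversed network $B$. The entry is \emph{dirty} for $J$ if, in some update at a vertex of $B$ since the snapshot, it was not clear for $J$. Otherwise it is \emph{clean}.

List the entries of each hole of $B$ linearly. A \emph{run} of $J$ is a maximal interval of such a list whose entries are either all clean, or all dirty with the same label. A \emph{break} of $J$ is a pair of adjacent entries in different runs. Let $N$ be the total number of breaks over all exit blocks. The total number of pairs of an exit block and an entry of its child is $\Ot(K^2/L)$.

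\begin{lemma}\label{lem:runs}
Let $Q$ be a run of $J$, let $v_J$ be the first exit of $J$, and let $v\in J$. If $Q$ is clean, then $w(p,v)$ equals its snapshot value for all $p\in Q$. If $Q$ is dirty, then $w(p,v)-w(p,v_J)$ is the same for all $p\in Q$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:marks}(3) and Lemma~\ref{lem:rigid}, respectively, to the reversed child.
\end{proof}

\begin{invariant}\label{inv}
Between updates, we store the labels, dirty flags and runs of all exit blocks, and $N\le KL$. For each block $I=[a,b]$ we store:
\begin{enumerate}[noitemsep]
\item handles of $\pi_a(v)$ and $\pi_b(v)$ for all $v\in V$, and the classes of $I$;
\item a set $\Lambda_I\subseteq V$ of \emph{light} ports, containing exactly $\min\{|C|,L\}$ members of each class $C$;
\item for each inner source $m$, a handle of $\pi_m(v)$ for every $v\in\Lambda_I$;
\item for each inner source $m$, exit envelopes $E_m$ over the \emph{snapshot} matrices, one for each child. They contain each $p\in\Lambda_I$ that is an entry of a child, with value $d_m(p)$.
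\end{enumerate}
\end{invariant}

Every class has a light member. By Lemma~\ref{lem:rigid}, items (1)--(3) therefore yield a handle of $\pi_m(v)$ in $\Ot(1)$ time for all $m$ and all $v\in V$, without consulting the children. In particular, they give a path oracle for $P$.

\paragraph*{Initialization.}
We apply Lemma~\ref{lem:compose}(1) to every source, take a snapshot, declare all entries clean, choose the light ports arbitrarily and fill the envelopes. This takes $\Ot(K^2)$ time.

\paragraph*{Handling Weight Increases.}
An update at $y$ concerns only the nodes that contain $y$. We first call \textsc{AddTerminal}$(y)$ and perform Step~1 below at all these nodes, under the old lengths. We then change the length and perform Steps 2--6 at these nodes from the bottom up. Thus the children of $P$ are up to date when $P$ reaches Step~2. We keep the old items (1)--(3) of Invariant~\ref{inv} until the end of the update, and refer to them as the \emph{old oracle}.

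\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*]
\item For every block $I$, classify each $v\in V$ as clear, covered or mixed. Let $B$ be the child containing $y$. For every exit block $J$ of $B$, classify the entries of $B$, and flag those that are not clear as dirty for $J$.

\item For every block $I$, let $R_I$ be the set of light ports that are not clear for $I$. Remove them from $\Lambda_I$ and from the envelopes $E_m$ of its inner sources.

\item Recompute the labels and runs for the exit blocks of $B$. If now $N>KL$, take a new snapshot of all children, declare all entries clean, and rebuild all $E_m$ from the remaining light ports.

\item For every exit block $J$ of every child, and every dirty run $Q$ of $J$, build the source envelope of $Q\cap V$ using the old oracle (Lemma~\ref{lem:srcenv}). The value of $p$ is the current $w(p,v_J)$. Its domain is the union of the blocks for which $p$ is clear.

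\item For every block $I=[a,b]$, recompute the paths from $s_a$ and $s_b$ by Lemma~\ref{lem:compose}(1), and recompute the classes. Add a set $A_I$ of ports to $\Lambda_I$ so that item (2) of the invariant holds again.

\item For every block $I$ and every inner source $m$, compute handles of $\pi_m(v)$ for $v\in A_I$, as described below. Store them, and insert these ports into $E_m$. When all holes of $P$ are done, recompute its Monge cover.
\end{enumerate}

Step~4 is legitimate by Lemma~\ref{lem:marks}(1). On the domain of $p$, the old and new values of $d_m(p)$ agree by Lemma~\ref{lem:marks}(3). Step~5 is possible because clear ports keep their labels. Indeed, the remaining light ports of a new class all come from one old class, so there are at most $L$ of them.

\paragraph*{Computing the New Paths.}
We now describe Step~6 for a block $I=[a,b]$. All classes below are the new ones. The \emph{root} of a class is a member with the smallest $d_a$. The \emph{offset} of a member $v$ is $o(v)=d_a(v)-d_a(\text{root})\ge0$. By Lemma~\ref{lem:rigid}, $d_m(v)=d_m(\text{root})+o(v)$ for all $m\in I$.

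A class is \emph{settled} if it contains a port that is clear for $I$, and \emph{open} otherwise. For a settled class, the old oracle gives the new path to a clear member, and Lemma~\ref{lem:rigid} gives the paths to all other members. It remains to find the paths to the roots of the open classes, which we call \emph{open roots}. All light members of an open class are in $A_I$, so there are at most $|A_I|$ open roots.

For each heavy class $C$ we build exit envelopes over the \emph{current} matrices, containing the members of $C$ with their offsets as values. For each open root $v$ we query them to get the \emph{candidate} of $C$ for $v$. This is the member $p$ of $C$, among those that are entries of $B_v$, that minimizes $o(p)+w(p,v)$. We sort the candidates for $v$ by the order $\prec_v$ of the network $B_v$.

We process the inner sources by halving. The call on an interval $[a',b']$ with $b'-a'\ge2$ processes $m=\lfloor(a'+b')/2\rfloor$, and then recurses on $[a',m]$ and $[m,b']$. The first call is on $[a,b]$. When $m$ is processed, we know the paths from $s_{a'}$ and $s_{b'}$ to every open root $v$, and the entries $p_{a'}(v)$ and $p_{b'}(v)$. If $[a',b']$ is regular for $v$, the \emph{window} of $v$ is the set of entries $p$ of $B_v$ with
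\[
p_{a'}(v)\preceq_v p\preceq_v p_{b'}(v).
\]
Otherwise, the window consists of all entries of $B_v$. By \eqref{eq:shift}, applied to $B_v$, the window meets each hole in a cyclic interval, which we find by binary search. Let $J_v$ be the exit block containing $v$. We \emph{select} the candidates for $v$ that lie in the window, and the runs of $J_v$ that meet it.

\begin{lemma}\label{lem:window}
The entry $p_m(v)$ lies in the window of $v$. Moreover, fix $v$ and a recursion depth, and consider the calls at that depth in all blocks that have $v$ as an open root. The windows of the regular calls are intervals of $\prec_v$ that overlap at most in their endpoints, and at most one call is irregular.
\end{lemma}
\begin{proof}
If $p_i(v)\ne p_j(v)$, then $\pi_i(v)$ and $\pi_j(v)$ merge where their last hops merge. So $s_i\prec_v s_j$ holds in $P$ exactly if $p_i(v)\prec_v p_j(v)$ holds in $B_v$. The first claim now follows from Lemma~\ref{lem:sandwich}(1). The calls at one depth have intervals that overlap at most in their endpoints. So the second claim follows from \eqref{eq:shift} and Lemma~\ref{lem:sandwich}(3).
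\end{proof}

To process $m$, we apply Lemma~\ref{lem:fr} to an auxiliary digraph $H_m$ with source $s_m$. Its other vertices are the ports of $A_I$ and the roots of all classes that are heavy or meet $A_I$. It has the following arcs, where $v$ ranges over the open roots.
\begin{enumerate}[label=(\alph*),noitemsep]
\item An arc from $s_m$ to each of these roots $z$ whose class is settled, of length $d_m(z)$.
\item An arc from the root of a class to each other member $p\in A_I$, of length $o(p)$.
\item An arc from each $p\in A_I\cup\{s_m\}$ that is an entry of $B_v$ to $v$, of length $w(p,v)$. These arcs are given by submatrices of the current Monge covers.
\item For each selected candidate $p$ for $v$, an arc from the root of its class to $v$, of length $o(p)+w(p,v)$.
\item For each selected run $Q$ of $J_v$, an arc from $s_m$ to $v$, of length $d_m(p)+w(p,v)$. If $Q$ is clean, $p$ is the answer of $E_m$ for $v$ and $Q$. If $Q$ is dirty, $p$ is the answer of the source envelope of $Q$ for $m$. The arc is omitted if there is no answer.
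\end{enumerate}

\begin{lemma}\label{lem:correct}
The distance from $s_m$ to every vertex $z$ of $H_m$ is $d_m(z)$. From a shortest path tree of $H_m$ we obtain $p_m(v)$ for every open root $v$, and a handle of $\pi_m(z)$ for every vertex $z$ of $H_m$, in $\Ot(1)$ time each.
\end{lemma}
\begin{proof}
Every arc from $z$ to $z'$ has length at least $d_m(z')-d_m(z)$, so distances in $H_m$ are not too small. By (a) and (b), it suffices to show that every open root $v$ is reached at distance $d_m(v)$. We use induction on $d_m(v)$. Let $p=p_m(v)$, which lies in the window by Lemma~\ref{lem:window}. If $p=s_m$, an arc of type (c) reaches $v$. Otherwise, let $C$ be the class of $p$ and let $z$ be its root. Then $d_m(z)\le d_m(p)<d_m(v)$. So if $z$ is a vertex of $H_m$, it is reached at the right distance, by (a) or by induction. There are three cases.

(1) Suppose that $p\in A_I$. Then arcs of types (b) and (c) lead from $z$ to $v$, with total length $o(p)+w(p,v)=d_m(v)-d_m(z)$.

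(2) Suppose that $C$ is heavy. Its candidate $p'$ satisfies $d_m(p')+w(p',v)\le d_m(p)+w(p,v)=d_m(v)$, so $p'=p$. Hence the candidate is selected, and the arc of type (d) has length $d_m(v)-d_m(z)$.

(3) Otherwise all members of $C$ are light and $p\notin A_I$. So $p$ survived Step~2, which means that it is clear for $I$ and is stored in $E_m$. The run $Q$ containing $p$ is selected. If $Q$ is clean, then by Lemma~\ref{lem:runs} the snapshot agrees with $w(\cdot,v)$ on $Q$, so $E_m$ returns a port at least as good as $p$. If $Q$ is dirty, then $m$ lies in the domain of $p$. By Lemma~\ref{lem:runs}, minimizing $d_m(\cdot)+w(\cdot,v_{J_v})$ over a subset of $Q$ is the same as minimizing $d_m(\cdot)+w(\cdot,v)$. So the source envelope returns a port at least as good as $p$. In both situations, the arc of type (e) has length $d_m(v)$.

Finally, the tree arc into an open root $v$ is defined through some entry $p$ with $d_m(p)+w(p,v)=d_m(v)$, and this must be $p_m(v)$. Take the open roots in order of increasing $d_m$. Then the class of $p$ is settled, or its root has been handled already, or $p=s_m$. Lemma~\ref{lem:rigid} gives a handle of $\pi_m(p)$, and we append the handle of the last hop. The other vertices of $H_m$ are handled by the same lemma.
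\end{proof}

The stored handles of the surviving light ports remain correct by Lemma~\ref{lem:marks}(3). Hence Invariant~\ref{inv} is restored.

\paragraph*{Running Time.}
We bound the cost of one update in terms of the sets $A_I$. We then bound the total size of these sets and the number of snapshots.

\begin{lemma}\label{lem:oneupdate}
In every update, $\sum_I|R_I|=O(K)$. Apart from taking a snapshot, which costs $\Ot(K^2)$, the update takes time $\Ot\bigl(K^{5/3}+K^{2/3}\sum_I|A_I|\bigr)$ at $P$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:marks}(1), there are at most $3K$ pairs of a block and a mixed port. By Lemma~\ref{lem:marks}(2), the covered ports of a block lie in one old class, so at most $L$ of them are light. Thus $\sum_I|R_I|\le 3K+L\cdot O(K/L)=O(K)$, and Step~2 takes $\Ot(KL)$ time.

Steps 1, 3 and 5 spend $\Ot(1)$ time per pair of a block and a port, or of an exit block and an entry. The runs of an exit block are disjoint, so the same holds for Step~4. These steps cost $\Ot(K^2/L)$ in total.

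In Step~6, the envelopes of the heavy classes cost $\Ot(K)$ per block. Computing and sorting the candidates costs $\Ot(K/L)$ per open root. Not counting arcs of types (d) and (e), processing an inner source costs $\Ot(|A_I|+K/L)$, and this includes finding the windows. All of this sums to $\Ot\bigl(K^2/L+(K/L+L)\sum_I|A_I|\bigr)$.

Each arc of type (d) or (e) costs $\Ot(1)$, and we count them with Lemma~\ref{lem:window}. Fix a recursion depth. Within one block, a candidate for $v$ is interior to at most one regular window, and each window has two endpoints. Adding the irregular call, we get $O(K/L+L)$ arcs of type (d) per open root.

For type (e), fix $v$, and let $q_v$ be the number of blocks in which it is an open root. There are at most $Lq_v$ windows for $v$. On each hole of $B_v$, the regular ones are cyclic intervals that overlap at most in their endpoints. So all the windows together meet runs $\Ot(N_v+1+Lq_v)$ times, where $N_v$ is the number of breaks of $J_v$. After Step~3 we have $\sum_vN_v\le LN\le KL^2$. Also $\sum_vq_v\le\sum_I|A_I|$.

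There are $O(\log n)$ depths, and $L=\Theta(K^{1/3})$, so the bound follows.
\end{proof}

\begin{lemma}\label{lem:added}
Over $t$ updates, the sets $A_I$ have total size $O(K^{5/3}+tK)$.
\end{lemma}
\begin{proof}
An update changes $\sum_I|\Lambda_I|$ by $\sum_I|A_I|-\sum_I|R_I|$. The sum $\sum_I|\Lambda_I|$ always lies between $0$ and $O(K^2/L)$. Now apply the first claim of Lemma~\ref{lem:oneupdate}.
\end{proof}

\begin{lemma}\label{lem:snapshots}
Over $t$ updates, Step~3 takes $\Ot(K^{1/3}+t/K^{1/3})$ snapshots.
\end{lemma}
\begin{proof}
By a \emph{pair} we mean an exit block $J$ together with two adjacent entries of a hole of its child. Let $\Psi$ be the number of pairs whose two entries currently have different labels for $J$. Then $0\le\Psi\le\Ot(K^2/L)$.

Consider the period between two consecutive snapshots, and suppose that it contains $j$ updates. A pair is \emph{touched} once one of its entries becomes dirty. It is \emph{ordinary} if both entries are covered in the update that first touches it. All other touched pairs are \emph{special}.

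One update creates $\Ot(K)$ special pairs. Indeed, a new special pair either contains a mixed entry, or consists of a covered entry and a clear one. By Lemma~\ref{lem:marks}(1), each entry is mixed for at most three exit blocks per hole, so there are $\Ot(K)$ pairs of the first kind. In a pair of the second kind, the path to the first exit of $J$ contains $y$ for exactly one of the two entries. By Lemma~\ref{lem:marks}(4), there are at most two such pairs for each exit block and each hole. So the number $\sigma$ of special pairs in the period is $\Ot(jK)$.

Clean entries keep their labels, by Lemma~\ref{lem:marks}(3). So untouched pairs contribute equally to $\Psi$ at both ends of the period. By Lemma~\ref{lem:marks}(2), the two entries of an ordinary pair had equal labels when it was first touched, and hence at the start of the period. Let $\nu$ be the number of ordinary pairs with different labels at the end. The increase $\Delta\Psi$ over the period is then at least $\nu-\sigma$.

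An untouched pair is not a break. Both entries of an ordinary pair are dirty, so it is a break only if their labels differ. Therefore, at the end of the period,
\[
KL<N\le\nu+\sigma\le\Delta\Psi+2\sigma=\Delta\Psi+\Ot(jK).
\]
Summing over all completed periods, the terms $\Delta\Psi$ telescope. So the number of snapshots is at most $\Ot(K^2/L+tK)/(KL)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decremental}]
Initializing the nodes from the bottom up takes $\Ot(|Z|+\sum_PK_P^2)=\Ot(|Z|+k_Z^2)$ time, by Lemma~\ref{lem:tree}. By Lemmas~\ref{lem:oneupdate}--\ref{lem:snapshots}, a node $P$ that is involved in $t_P$ updates spends $\Ot(K_P^{7/3}+t_PK_P^{5/3})$ time on them. We have $K_P=O(\sqrt r)$ and $\sum_Pt_P=O(t\log n)$. Hence the sum over all nodes is $\Ot(r^{1/6}\sum_PK_P^2+t\,r^{5/6})$. The calls to \textsc{AddTerminal} add $\Ot(t\sqrt r)$.
\end{proof}

\subsection{Extension to Weight Decreases}\label{sec:decrease}

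A weight decrease can be laid over the existing oracles without modifying them. This idea is due to Das, Probst Gutenberg and Wulff-Nilsen~\cite{DPW22}.

\begin{lemma}\label{lem:decrease}
Suppose that all nodes of a piece have path oracles and Monge covers. After $t$ given weight decreases, we can provide path oracles and Monge covers for all nodes in $\Ot(t\sqrt r)$ time, leaving the original structures intact.
\end{lemma}
\begin{proof}
For each node, entry $x$ and hole $h$, we keep an initially empty search tree of disjoint intervals of exits of $h$. Each interval is tagged with one of the decreases. To answer a query $(x,v)$ we look up $v$. If it is untagged, we ask the original oracle. If it is tagged with a decrease at $y$, we concatenate the handles from $x$ to $y$ and from $y$ to $v$ that were stored with that decrease.

We process the decreases one at a time. Let the half-arc $e$ leave $y$, and visit the nodes $P$ containing $y$ from the bottom up. As the children of $P$ are up to date, one step of \textsc{AddTerminal}$(y)$ gives the new shortest paths from the entries of $P$ to $y$ and from $y$ to its exits. We store their handles. Let $D$ be the matrix of $P$ before this decrease, and let
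\[
\delta(x,v)=D[x,v]-d(x,y)-d(y,v).
\]
If the new shortest path from $x$ to $v$ uses $e$, then $\delta(x,v)>0$. Otherwise the path and its length are unchanged, and $\delta(x,v)\le0$. For fixed $x$ and $h$, the exits of the first kind are the exits on $h$ below $e$ in the shortest path tree from $x$. As in Lemma~\ref{lem:marks}(4), they form a cyclic interval.

The matrix $\delta$ differs from $D$ by row and column terms, so it is Monge on every member of the Monge cover of $D$. The SMAWK algorithm~\cite{SMAWK} finds all row minima and maxima of a Monge matrix by reading a number of elements linear in its dimensions. So in $\Ot(\sqrt r)$ time we find, for every $x$ and $h$, exits on $h$ that minimize and maximize $\delta(x,\cdot)$. These show whether the cyclic interval is empty or full. If it is neither, they provide one exit inside it and one outside, and two binary searches find its ends. We tag the interval, overwriting older tags. This creates $O(1)$ intervals, so it takes $\Ot(1)$ amortized time. Finally, we compute a new Monge cover of $P$ by Lemma~\ref{lem:cover}. Each of the $O(\log n)$ nodes costs $\Ot(\sqrt r)$.
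\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schur}]
We first treat a piece $Z$. Divide its updates into \emph{epochs} of $T=\lceil r^{1/3}\rceil$ updates. The \emph{base weight} of an arc is the largest weight it has had in the current epoch. Base weights only increase, and we maintain them by Theorem~\ref{thm:decremental}, starting afresh in each epoch. At any time, at most $T$ arcs have a current weight below their base weight. After each update, we discard the previous overlay and apply Lemma~\ref{lem:decrease} to these arcs. This takes $\Ot(T\sqrt r)=\Ot(r^{5/6})$ time, and it gives path oracles and Monge covers for all nodes under the current weights.

An epoch with $t\le T$ updates thus costs $\Ot\bigl(r^{1/6}(|Z|+k_Z^2)+t\,r^{5/6}\bigr)$. The first term is $\Ot(r^{7/6})=\Ot(T\,r^{5/6})$. For every epoch but the first, we charge it to the $T$ updates of the preceding epoch. So $U$ updates in $Z$ take total time
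\begin{equation}\label{eq:piece}
\Ot\bigl(r^{1/6}(|Z|+k_Z^2)+U\,r^{5/6}\bigr).
\end{equation}

Now consider a graph as in the theorem. Attach to every terminal a new neighbor inside its face, by an edge of weight zero, and pass to the normal form. The network of all vertices except the new neighbors has $O(r)$ vertices, $O(\sqrt r)$ ports and $O(1)$ holes. These are the only properties of a piece that we have used.
\end{proof}

\subsection{Extension to Dynamic All-Pairs Distances}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We maintain every piece as above. An update belongs to exactly one piece. We have $\sum_Z|Z|=O(n)$ and $\sum_Zk_Z^2\le O(\sqrt r)\sum_Zk_Z=O(n)$. So initialization takes $\Ot(n)$ time, and summing \eqref{eq:piece} over the pieces gives total update time $\Ot(nr^{1/6}+U r^{5/6})$.

To answer \textsc{Distance}$(s,t)$, start with the set of all pieces. As long as the set has a non-leaf node that contains $s$ or $t$, replace that node by its children. The resulting networks partition the half-arcs of $G$, and they share only ports. Two of them are the leaves of $s$ and $t$, or one if $s=t$. By Lemma~\ref{lem:tree}, they have $O(n/\sqrt r+\sqrt r\log n)$ ports in total.

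Form a digraph from the half-arcs of these leaves and the current Monge covers of all the other networks. Its arcs correspond to paths of $G$, and a shortest path from $s$ to $t$ in $G$ splits at the ports into such arcs. So it preserves the distance from $s$ to $t$, which Lemma~\ref{lem:fr} computes in $\Ot(n/\sqrt r)$ time.

Setting $r=n^{3/4}$ gives $r^{5/6}=n/\sqrt r=n^{5/8}$ and $nr^{1/6}=n^{9/8}$.
\end{proof}

\appendix
\section{Missing Proofs from Section~\ref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:division}]
If $N\le\rho^2$, use a single part. If $\rho$ is bounded by a constant, use singletons. Otherwise, triangulate the plane graph induced by $X$, and apply the following theorem of Klein, Mozes and Sommer~\cite{KMS13}. For every $r'$ above some constant, the edges of a biconnected triangulated plane graph with $N$ vertices can be covered, in linear time, by $O(N/r')$ regions. Each region has $O(r')$ vertices and $O(\sqrt{r'})$ boundary vertices, which are the vertices it shares with other regions. The boundary vertices of a region lie on $O(1)$ of its faces.

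Choose $r'=\Theta(\rho^2)$ so that each region has at most $\rho^2$ vertices, and drop the triangulating edges. Every boundary vertex becomes a part by itself. The other parts are the connected components that remain when the boundary vertices are removed. Degrees are at most three, so $O(N/\rho)$ edges join different parts.

A component lies in one region, and each edge leaving it ends at a boundary vertex of that region. So there are $O(\rho)$ such edges. An open face of the region, together with the boundary vertices on it, is a connected set disjoint from the component. It therefore lies in a single face of the component. Hence the leaving edges lie in $O(1)$ faces.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
Sizes halve at each level, which bounds the height. A port of a child is either a port of the parent, or lies on an edge cut at the parent. Each hole of the parent is contained in one face of the child, and the newly cut edges lie in $O(1)$ faces. So each level adds $O(1)$ holes.

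Splitting a node $A$ creates $O(\sqrt{|A|})$ ports. Summing a geometric series over the ancestors of $P$ gives $K_P=O(k_Z+\sqrt{|Z|})=O(\sqrt r)$.

For the last claim, fix a depth. Group the ports of a node $P$ at this depth by their origin, which is either the boundary of $Z$ or the split of an ancestor $A$. There are $O(\log n)$ groups. By the Cauchy--Schwarz inequality, the squared number of ports of $P$ is at most $O(\log n)$ times the sum of the squared group sizes. Over all nodes at this depth, the groups originating at $A$ have total size $O(\sqrt{|A|})$, so their squares sum to $O(|A|)$. Likewise, the boundary of $Z$ contributes $O(k_Z^2)$. The claim follows, because $\sum_A|A|=O(|Z|\log n)$ and $K_P$ exceeds the number of ports of $P$ by $O(\sqrt{|P|})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:generic}]
Fix the weights and a family of vectors with coordinates in $\{0,1,2\}$, indexed by half-arcs. We claim that the vector of minimum length is unique with probability $1-O(n^{1-c'})$. Fix all random values except that of one half-arc $e$. As a function of this value, the minimum length is concave and piecewise linear with slopes in $\{0,1,2\}$, so it has at most two breakpoints. Two minimizers can differ at $e$ only at a breakpoint. A union bound over $e$ proves the claim.

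For (1), take the family of simple paths between two vertices. For (2), take all sums of two simple paths that connect $\{x,x'\}$ to $\{u,u'\}$ in either of the two ways. If equality holds, then both sides are minimizers, so they are the same vector.

For a fixed sequence of polynomially many operations, only polynomially many families arise, and a union bound applies. The same holds for collisions of fingerprints. Until the first error, every answer is the true distance, which does not depend on the random choices. So an adaptive adversary issues the same operations as it would against an error-free algorithm, and its sequence may be regarded as fixed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
There are $O(\log^2n)$ ordered pairs of holes, and we cover the entries of $h$ and the exits of $h'$ for each pair separately. We will give each pair $(u,v)$ of an entry and an exit one of at most three \emph{colors}, with two properties. First, for each $v$, the entries split into a prefix and a suffix of constant color. Second, every submatrix of a single color is Monge, under a fixed order of the columns.

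Given such a coloring, we find the splitting point of each $v$ by binary search, and we decompose its prefix and suffix into $O(\log n)$ dyadic intervals. For each dyadic interval and each color, the exits that use this interval with this color form the columns of one member of the cover. Every port occurs in $O(\log n)$ of these members.

Suppose that $h=h'$. Number the ports linearly around the hole, and color $(u,v)$ according to whether $u<v$. Let $u<u'$ and $v<v'$ span a submatrix of one color. The ports appear in the order $u,u',v,v'$ or $v,v',u,u'$. So the shortest paths from $u$ to $v$ and from $u'$ to $v'$ meet. Exchanging their suffixes gives the Monge inequality for the reversed order of the columns.

Suppose that $h\ne h'$. From each of the two holes, remove an open disc whose boundary passes through its ports. This leaves an annulus. During preprocessing, we fix a simple curve $\gamma$ that joins the two boundary circles by following a simple path in the dual graph. The color of $(u,v)$ is the signed number $\omega(u,v)$ of crossings of the shortest path from $u$ to $v$ with $\gamma$. Each half-arc lies in one node per depth, so it needs $O(\log^3n)$ crossing counters in all. Handles store their sums, so the path oracle provides $\omega(u,v)$.

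Cut the annulus along $\gamma$, and glue infinitely many copies of it into a strip. Number the entries and the exits from left to right within a copy. The shortest path from $u$ to $v$ lifts to a path from copy $0$ of $u$ to copy $\omega(u,v)$ of $v$. The tree of shortest paths into $v$ lifts to pairwise disjoint translates, each touching both sides of the strip. By planarity, the entries of different translates do not interleave. So the entries of one translate, which are one copy of each entry of $h$, are consecutive along the strip. Hence $\omega(\cdot,v)$ is constant on a prefix and on the complementary suffix, and the two values differ by at most one. By symmetry the same holds for $\omega(u,\cdot)$, so $\omega$ takes at most three values.

Finally, let $u<u'$ and $v<v'$ span a submatrix of one color. The lifts of the paths from $u$ to $v'$ and from $u'$ to $v$ start in the same copy and end in the same copy, in opposite orders. So they meet, and exchanging their suffixes gives the Monge inequality.
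\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exitenv}]
Each port occurs in $\Ot(1)$ members of the cover, so it suffices to handle one Monge matrix $A$. Build a balanced binary tree over its rows, allocating only the nodes that have a stored row below them.

Consider a node that has stored rows below both children. If $i<i'$, then $A[i,j]-A[i',j]$ is non-decreasing in $j$. So the columns in which the best row of the left child is at least as good as that of the right child form a prefix. We store the end of this prefix at the node. The best row below any node, for a given column, is then found by one descent.

An insertion or deletion affects $O(\log n)$ nodes. We recompute their prefixes from the bottom up, each by a binary search with two descents per step. A query splits its interval into $O(\log n)$ nodes and descends from each of them.
\end{proof}

\end{document}
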